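\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fG}{{\mathfrak G}}
\newcommand{\fK}{{\mathfrak K}}
\newcommand{\fP}{{\mathfrak P}}
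\newcommand{\cS}{{\mathcal S}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bn}{{\boldsymbol\nu}}
\newcommand{\ovl}{\overline}

\title[Canonical semisimplification and iterated logarithms]
{Canonical semisimplification and iterated logarithms for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over a field $k$ of characteristic $0$. A subgroup of $G(k)$ degenerates to a $G$-completely reducible subgroup, its semisimplification. We show that the degeneration can be chosen so as to commute with every homomorphism of reductive groups. In particular, the finite-dimensional representations of any group over $k$ carry canonical filtrations, with semisimple quotients, that respect tensor products. The degeneration is given by cocharacters $\lambda_1,\ldots,\lambda_r$ obtained by iterating Kempf's optimal construction, and the proof is analytic. We show that the harmonic map heat flow of an arbitrary representation of the fundamental group of a closed manifold in a real or complex reductive group escapes to infinity along $\frac12(\lambda_1\log t+\lambda_2\log\log t+\cdots)$, and converges once this motion is removed. We prove the same for the Kempf--Ness flow of a semistable point. This establishes, in a sharper form, a conjecture of Ib\'a\~nez N\'u\~nez which generalises a theorem of Haiden, Katzarkov, Kontsevich and Pandit.
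\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper shows that in characteristic $0$ there is a functorial way to semisimplify a subgroup $H$ of a reductive group $G$, and that natural gradient flows find it. Extending work of Serre \cite[\S 3.2.4]{serre}, Bate, Martin and R\"ohrle \cite{BMR} define a semisimplification of $H$ to be a $G$-completely reducible limit of $H$ along a cocharacter, and they prove that this limit is unique up to conjugacy. The cocharacter is far from unique. In \cite[\S 5]{BMR} they narrow down the choice using the Tits Centre Conjecture and Kempf's optimal cocharacters, and so obtain parabolic subgroups that are stable under the automorphisms of $G$ preserving $H$. We obtain compatibility with \emph{all homomorphisms} from $G$ to other reductive groups.

The simplest case is that of the subgroup of $\GL_n(\CC)$ generated by a unipotent matrix $\exp e$. Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ and put $\lambda=h/2$. The filtration defined by $\lambda$ is the monodromy filtration; it depends only on $e$ and it respects tensor products \cite[\S 1.6]{deligne}. It can also be seen dynamically. For $n=2$, our matrix acts on the upper half-plane by $z\mapsto z+1$. There is no closed geodesic in the quotient, and the heat flow pushes a closed horocycle of height $y$ up the cusp according to $\dot y=1/y$. Thus $y\sim\sqrt{2t}$, and the flow converges after we apply $\exp(-\frac12\lambda\log t)$.

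In general one cocharacter is not enough to describe the flow. Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} discovered that the natural gradient flow on the metrics of a quiver representation is governed, up to a bounded error, by a sequence of filtrations, which appear with coefficients $\log t$, $\log\log t$, and so on. They also treated the Yang--Mills flow for vector bundles on a Riemann surface \cite{HKKP2}. Ib\'a\~nez N\'u\~nez \cite{IN} related their work to that of Kirwan \cite{kirwan2} and defined an \emph{iterated balanced filtration} for actions of arbitrary reductive groups, and indeed for stacks. It is represented by commuting rational cocharacters $\lambda_1,\ldots,\lambda_r$, the first of which is Kempf's. He conjectured that it describes the Kempf--Ness flow of any semistable point up to a bounded error.

In Theorem~\ref{thm:flow} we prove that this flow, translated by
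$$
\exp\tfrac12\big(\lambda_1\log t+\lambda_2\log\log t+\cdots+\lambda_r\underbrace{\log\cdots\log}_{r}t\big),
$$
actually \emph{converges}. This holds for real as well as complex groups, and it implies the conjecture (Corollary~\ref{cor:conj}).

In Theorem~\ref{thm:heat} we prove the same statement for the harmonic map heat flow of any homomorphism $\rho$ from the fundamental group of a closed Riemannian manifold to a real or complex reductive group. The limit is a harmonic map for the semisimplification of $\rho$. For completely reducible $\rho$, harmonic maps exist by work of Corlette \cite{corlette} and Donaldson \cite{donaldson}. For general $\rho$ and $G=\GL_n(\CC)$, Pan, Shen and Zhang \cite{PSZ} identified the limiting flat bundle with the graded object of a Jordan--H\"older filtration. Theorem~\ref{thm:heat} determines the direction and the rate of escape. It also shows that the mean energy exceeds its limiting value by $|\lambda_1|^2/4t+o(1/t)$, whatever the metric on the manifold and the initial map (Corollary~\ref{cor:energy}).

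Homomorphisms of reductive groups take heat flows to heat flows. This yields the functoriality of the sequence $(\lambda_i)$ attached to a subgroup, over any field of characteristic $0$ (Theorem~\ref{thm:functor}). The resulting statement about tensor products (Corollary~\ref{cor:tensor}) contains both the property of the monodromy filtration recalled above and Chevalley's theorem that a tensor product of semisimple representations is semisimple.

The idea of comparing the flow with an approximate solution having integrable error is taken from \cite{HKKP}. We construct such solutions from a transverse slice to the closed orbit by a Lyapunov--Schmidt reduction. Convergence comes from the dissipation term in the comparison inequality, which allows the approximation to be restarted at late times with an error tending to zero.

\section{Sequences of cocharacters}
\label{sec:cochar}

Throughout, $k$ is a field of characteristic $0$ and $G$ is a reductive $k$-group, not necessarily connected, with Lie algebra $\fg$. A $G$-module is a finite-dimensional rational representation over $k$. Orbits $G\cdot v$ and their closures are taken over $\ovl k$, in the Zariski topology. A \emph{cocharacter} means a rational multiple of a $k$-homomorphism ${\mathbb G}_m\to G$, and we identify it with its derivative in $\fg$. When a cocharacter $\lambda$ is understood, $V_a$ is the $a$-eigenspace of $\lambda$ on a module $V$, and $v_a$ is the component of $v\in V$ in $V_a$. We write $V_{\geq a}$ and $v_{>a}$ for the obvious sums.

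Fix a $G$-invariant symmetric bilinear form $(\ ,\ )$ on $\fg$ which is rational and positive definite on the cocharacters of a maximal torus of $G_{\ovl k}$, for instance the trace form of a faithful module. Put $|\lambda|^2=(\lambda,\lambda)$. Reductive subgroups are given the restricted form. If $R$ is a connected reductive subgroup and $\lambda\neq0$ is a cocharacter of $R$, then a positive multiple of $(\lambda,\cdot)$ is the derivative of a character of the centraliser $C_R(\lambda)$. We write $C_R(\lambda)^\perp$ for the identity component of its kernel. This is a reductive group of dimension less than $\dim R$.

A \emph{sequence} is a tuple $\bl=(\lambda_1,\ldots,\lambda_r)$ of commuting cocharacters, where $r\geq0$ and trailing zeros are ignored. Let $\QQ^\infty$ be the group of finitely supported sequences of rational numbers, ordered lexicographically. The joint eigenspaces of $\bl$ grade each module $V$ by $\QQ^\infty$, and we let $F^b_\bl V$ be the sum of those of weight at least $b$. For small rational $\epsilon>0$, let $\nu$ be a positive multiple of $\sum\epsilon^{i-1}\lambda_i$ which is a genuine one-parameter subgroup. Define $P_\bl$ to be the group of $g\in G$ for which
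$$
c_\bl(g):=\lim_{s\to0}\nu(s)g\nu(s)^{-1}
$$
exists. This is an R-parabolic subgroup in the sense of \cite[\S 2]{BMR}, independent of $\epsilon$. The homomorphism $c_\bl$ has kernel $R_u(P_\bl)$, and its image is the centraliser of $\bl$. We call two sequences $\bl$ and $\bn$ \emph{equivalent} if they are conjugate under $R_u(P_\bl)(k)$. Equivalent sequences define the same filtration on every module. There is a converse.

\begin{lem}
\label{lem:filt}
If $\bl$ and $\bn$ define the same filtration on a faithful module $V$, then they are equivalent.
\end{lem}

\begin{proof}
The two gradings split the same filtration. So there is $u\in\GL(V)(k)$ with $u\bl u^{-1}=\bn$ such that $u-1$ strictly raises the filtration. With $\nu$ as above, $\nu(s)u^{-1}\nu(s)^{-1}\to1$ as $s\to0$. Both $\nu$ and $u\nu u^{-1}$ take values in $G$, so $u=\lim_{s\to0}(u\nu(s)u^{-1})\nu(s)^{-1}$ lies in $G$, and hence in $R_u(P_\b1)$.
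\end{proof}

For the rest of this section let $k=\RR$ or $\CC$. We recall some standard facts; see \cite{mostow}, \cite{RS}. A maximal compact subgroup $K$ of $G(k)$ gives Cartan decompositions $\fg=\fk\oplus\fp$ and $G(k)=K\exp\fp$. If $k=\CC$ then $\fp=i\fk$. The form is positive definite on $\fp$ and negative definite on $\fk$, and its real part vanishes on $\fk\times\fp$. Every cocharacter is $G(k)$-conjugate to one in $\fp$. Every module has a \emph{compatible} real inner product: one that is $K$-invariant, makes the elements of $\fp$ symmetric, and is the real part of a Hermitian form if $k=\CC$.

The symmetric space $\cS=K\backslash G(k)$ is complete, simply connected and non-positively curved, and $G(k)$ acts on it isometrically on the right. Its geodesics are the curves $Ke^{s\xi}g$ with $\xi\in\fp$, and $d(Kg,Ke^\xi g)=|\xi|$. We identify the velocity of a curve $Kg(t)$ with the component $(\dot gg^{-1})_\fp$.

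A connected $k$-subgroup $R$ is \emph{self-adjoint} if its Lie algebra satisfies $\fr=(\fr\cap\fk)\oplus(\fr\cap\fp)$. All of the above then applies to $R$ and $K\cap R$, and the symmetric space of $R$ is totally geodesic in $\cS$. If $\lambda\in\fr\cap\fp$ is a non-zero cocharacter, then $C_R(\lambda)^\perp$ is again self-adjoint.

Write $\log_i$ for the $i$-fold iterate of $\log$. For large $t$ put
$$
a_\bl(t)=\exp\Big(-\frac12\sum_{i=1}^r\lambda_i\log_it\Big).
$$

\begin{lem}
\label{lem:asymp}
\begin{itemize}
\item[(i)] If $u\in R_u(P_\bl)(k)$ then $a_\bl(t)ua_\bl(t)^{-1}\to1$, locally uniformly in $u$.
\item[(ii)] If $d(Ka_\bl(t),Ka_\bn(t))$ is bounded as $t\to\infty$, then $\bl$ and $\bn$ are equivalent.
\end{itemize}
\end{lem}

\begin{proof}
The element $a_\bl(t)$ acts in weight $b$ by the scalar $\omega_b(t)=\exp(-\frac12\sum b_i\log_it)$, and $\omega_c/\omega_b\to0$ whenever $c>b$. Part (i) follows. It also follows that $F^b_\bl V$ consists of the $v$ with $\|a_\bl(t)v\|=O(\omega_b(t))$. In (ii), $a_\bl(t)a_\bn(t)^{-1}$ stays in a compact set, so the two filtrations agree and Lemma~\ref{lem:filt} applies.
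\end{proof}

\section{Balanced sequences}
\label{sec:bal}

Now $k$ is again any field of characteristic $0$. Recall that the stabiliser of a point with closed orbit is reductive, by Matsushima's theorem.

\begin{defn}
\label{defn:bal}
Let $V$ be a $G$-module and $v\in V$. A cocharacter $\lambda\neq0$ is \emph{balanced for $v$} if the following hold.
\begin{itemize}
\item[(B1)] We have $v=v_0+v_1+v_{>1}$, and $G\cdot v_0$ is closed.
\item[(B2)] Let $R$ be the identity component of the stabiliser of $v_0$, put $G'=C_R(\lambda)^\perp$ and $V'=V/\fg v_0$, and let $v'$ be the image of $v_1$ in $V'$. Then $0\notin\ovl{G'\cdot v'}$.
\end{itemize}
We call $(G',V',v')$ the \emph{derived triple}. The empty sequence is \emph{balanced for $v$} if $G\cdot v$ is closed. For $r\geq1$, the sequence $(\lambda_1,\ldots,\lambda_r)$ is \emph{balanced for $v$} if $\lambda_1$ is balanced for $v$ and $(\lambda_2,\ldots,\lambda_r)$ is a sequence in $G'$ that is balanced for $v'$.
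\end{defn}

These conditions are unaffected by extension of the field. Subscripts denoting weights always refer to $\lambda_1$, which is taken to be $0$ if $r=0$. Note that every $\lambda_i$ fixes $v_0$.

\begin{lem}
\label{lem:embed}
Let $\phi\colon V\to W$ be a $G$-equivariant closed embedding of $G$-modules, not necessarily linear. A sequence is balanced for $v$ if and only if it is balanced for $\phi(v)$.
\end{lem}

\begin{proof}
The map $\phi$ preserves and reflects closedness of orbits and existence of limits, and it preserves stabilisers. Suppose $v=v_0+v_a+v_{>a}$ with $a>0$ and $v_a\neq0$. By Taylor expansion, $\phi(v)$ is $\phi(v_0)+d\phi_{v_0}(v_a)$ plus terms of weight greater than $a$. As $d\phi_{v_0}$ is injective, (B1) holds for $v$ if and only if it holds for $\phi(v)$. In that case $d\phi_{v_0}$ induces an injective $R$-homomorphism $V'\to W'$ taking $v'$ to $\phi(v)'$. Now use induction on $r$.
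\end{proof}

Suppose $G\cdot v$ is not closed, and let $S$ be the closed orbit in its closure. For a one-parameter subgroup $\nu$ such that $\lim_{s\to0}\nu(s)v$ exists, let $\alpha(\nu)$ be the least order of vanishing at $s=0$ of $F(\nu(s)v)$, where $F$ runs over the ideal of $S$. Extend $\alpha$ homogeneously to rational multiples. We use the following result of Kempf.

\begin{thm}[{\cite[Thms.\ 3.4 and 4.2]{kempf}}]
\label{thm:kempf}
The function $\alpha(\nu)/|\nu|$ attains a positive maximum over $\ovl k$. It is attained at a cocharacter $\lambda$ defined over $k$, and at all the $R_u(P_\lambda)$-conjugates of $\lambda$.
\end{thm}

We call a maximising cocharacter with $\alpha(\lambda)=1$ \emph{optimal}. The last step in the next proof is the familiar argument behind the Kirwan--Ness criterion for optimality \cite{kirwan}, \cite{ness}.

\begin{prop}
\label{prop:exist}
Every $v\in V$ has a balanced sequence. If $G\cdot v$ is not closed, then the first term can be taken to be optimal.
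\end{prop}

\begin{proof}
By induction on $\dim G$, it is enough to find a balanced optimal cocharacter when $G\cdot v$ is not closed. Let $\lambda$ be optimal, so that $v=v_0+v_{>0}$ with $v_0\in S$. Choose an $R$-stable complement $N$ to $\fg v_0$ in $V$. If $a>0$ and $\xi\in\fg_a$, then applying $\exp(-\xi)$ subtracts $\xi v_0$ from $v_a$ and does not change the components of lower weight. Working upwards through the weights, we find $u\in R_u(P_\lambda)(k)$ with $uv\in v_0+N$. By Theorem~\ref{thm:kempf}, $\lambda$ is optimal for $uv$. The assertion is invariant under $G(k)$, so we may assume that $v=v_0+w$ with $0\neq w\in N$.

The tangent space to $S$ at $v_0$ is $\fg v_0$, which meets $N$ trivially. Hence, if $\nu$ is a cocharacter of $R_{\ovl k}$ having only positive weights on $w$, then $\alpha(\nu)$ is the least of these weights. In particular (B1) holds. Suppose (B2) fails. By the Hilbert--Mumford Theorem there is a cocharacter $\nu$ of $G'_{\ovl k}$ whose weights on $w_1$ are all at least $1$. For small rational $\epsilon>0$ we then have
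$$
\alpha(\lambda+\epsilon\nu)\geq1+\epsilon,\qquad |\lambda+\epsilon\nu|^2=|\lambda|^2+\epsilon^2|\nu|^2 .
$$
This contradicts optimality.
\end{proof}

\begin{rem}
\label{rem:IN}
Definition~\ref{defn:bal} is an elementary reformulation of the construction in \cite{IN}. The first term of the iterated balanced filtration is the optimal cocharacter $\lambda$. One then blows up, takes the limit along $\lambda$ in the exceptional divisor, and repeats the construction in the centre of the corresponding stratum. In our notation the new point is $[v']\in{\mathbb P}(V'_1)$, with the action of $C_R(\lambda)$ and the linearisation shifted by $\lambda$. Since $\lambda$ acts trivially on ${\mathbb P}(V'_1)$ and is orthogonal to $G'$, this amounts to passing to the derived triple. Our proofs use only Definition~\ref{defn:bal}.
\end{rem}

Next we specialise to subgroups. Fix an embedding $G\subseteq\SL_n$, so that $G$ is closed in the matrix algebra $M_n$. Let $\Gamma$ be a group with generators $\gamma_1,\ldots,\gamma_m$, and let $\rho\colon\Gamma\to G(k)$ be a homomorphism. A sequence is \emph{balanced for $\rho$} if it is balanced for the tuple $v=(\rho(\gamma_i))\in V=M_n^m$, where $G$ acts by conjugation. Call $\rho$ \emph{reductive} if the Zariski closure of its image is reductive. This holds if and only if $k^n$ is a semisimple $\Gamma$-module, and if and only if $G\cdot v$ is closed \cite{rich}.

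\begin{lem}
\label{lem:cocycle}
Condition {\rm (B1)} holds for $v$ if and only if
$$
\rho(\gamma)=\exp(c(\gamma))\rho_0(\gamma)\quad\text{for all }\gamma\in\Gamma,
$$
where $\rho_0$ is a reductive homomorphism centralising $\lambda$ and $c(\gamma)\in\fg_{\geq1}$. In this case the component $c_1$ is a cocycle for $\Ad\circ\rho_0$, and there is an injective $R$-homomorphism $H^1(\Gamma,\fg)\to V'$ taking $[c_1]$ to $v'$.
\end{lem}

\begin{proof}
The tuple $v$ has no negative weights precisely when $\rho(\Gamma)\subseteq P_\lambda$. Then $\rho=\exp(c)\rho_0$, where $\rho_0=c_\lambda\circ\rho$ and $c$ takes values in $\fg_{>0}$. The lowest component of $\rho(\gamma)-\rho_0(\gamma)$ is that of $c(\gamma)\rho_0(\gamma)$, and the $\gamma$ with $c(\gamma)\in\fg_{\geq1}$ form a subgroup. This gives the first assertion. Comparing terms of weight $1$ in $\rho(\gamma\gamma')=\rho(\gamma)\rho(\gamma')$ shows that $c_1$ is a cocycle. Finally, the map $z\mapsto(z(\gamma_i)\rho_0(\gamma_i))$ embeds the cocycles in $V$ and takes the coboundaries onto $\fg v_0$.
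\end{proof}

By Lemmas~\ref{lem:embed} and \ref{lem:cocycle}, the balanced sequences for $\rho$ depend neither on the generators nor on the embedding of $G$.

Now let $H$ be any subgroup of $G(k)$. As in \cite[\S 3]{BMR}, a tuple ${\mathbf h}\in H^m$ is \emph{generic} if it generates the same subalgebra of $M_n$ as $H$ does. We say that a sequence is \emph{balanced for $H$} if it is balanced for a generic tuple. The choice of tuple does not matter. Indeed, any further element of $H$ equals $q({\mathbf h})$ for a non-commutative polynomial $q$, and Lemma~\ref{lem:embed} applies to ${\mathbf x}\mapsto({\mathbf x},q({\mathbf x}))$. So we can compare two generic tuples, even for different embeddings of $G$, by concatenating them.

\section{The Kempf--Ness flow}
\label{sec:flow}

In this section $k=\RR$ or $\CC$, except in Corollary~\ref{cor:unique}. Let $X$ be the set of $k$-points of a smooth closed $G$-stable subvariety of a module $V$. Give $X$ a $K$-invariant Riemannian metric, Hermitian if $k=\CC$.

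\begin{defn}
A \emph{gradient map} is a smooth $K$-equivariant map $\mu\colon X\to\fp$ such that, for each $\xi\in\fp$, the gradient of the function $(\mu,\xi)$ is the vector field $y\mapsto\xi y$. Fix $x\in X$. The \emph{defect} of a curve $Kg(t)$ in $\cS$ is the function
$$
\varepsilon(t)=\big|(\dot gg^{-1})_\fp+\mu(gx)\big| .
$$
A \emph{flow line} for $x$ is a curve with zero defect.
\end{defn}

\begin{ex}
\label{ex:linear}
If $X=V$ has a compatible inner product, then $(m(y),\xi)=\frac12\langle\xi y,y\rangle$ defines a gradient map $m$. If $G\cdot y$ is closed, then $G(k)y$ is closed in the usual topology, and $m$ vanishes at its vectors of least norm. If $k=\CC$, then any moment map for a $K$-invariant K\"ahler metric on $X$ gives a gradient map, via $\fp=i\fk$.
\end{ex}

\begin{lem}
\label{lem:contract}
Let $Kg(t)$ be a flow line and let $K\gamma(t)$ have defect $\varepsilon$. Write $Kg=Ke^\xi\gamma$ with $\xi(t)\in\fp$. Then
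\begin{equation}
\label{eqn:diss}
\frac12\frac{d}{dt}|\xi|^2\leq-\int_0^1\|\xi e^{s\xi}\gamma x\|^2\,ds+\varepsilon|\xi| .
\end{equation}
In particular, $|\xi(t)|\leq|\xi(T)|+\int_T^t\varepsilon$ for $t\geq T$.
\end{lem}

\begin{proof}
By the first variation formula, the left-hand side is at most $-(\xi,\mu(e^\xi\gamma x)-\mu(\gamma x))+\varepsilon|\xi|$. The derivative of $s\mapsto(\xi,\mu(e^{s\xi}\gamma x))$ is the integrand.
\end{proof}

Taking $\gamma$ constant shows that flow lines exist for all future time. We can now state the first of our two convergence theorems.

\begin{thm}
\label{thm:flow}
Let $\bl=(\lambda_1,\ldots,\lambda_r)$ be balanced for $x\in X$, and suppose that $\mu$ vanishes somewhere on $G(k)x_0$. Then for every flow line $Kg(t)$, the curve $Kg(t)a_\bl(t)^{-1}$ converges in $\cS$ as $t\to\infty$.
\end{thm}

The proof is by induction on $r$. We first isolate a model for the flow, which is used again in Section~\ref{sec:heat}. Write $a(t)=a_\bl(t)$. Consider the following data, with $r\geq1$:
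\begin{itemize}
\item a self-adjoint subgroup $R$ with $\lambda:=\lambda_1\in\fr\cap\fp$, and the group $G'=C_R(\lambda)^\perp$;
\item an $R$-module $N$ with a compatible inner product, and its gradient map $m\colon N\to\fr\cap\fp$ from Example~\ref{ex:linear};
\item a vector $w\in N_1$ such that $0\notin\ovl{G'\cdot w}$ and $(\lambda_2,\ldots,\lambda_r)$ is balanced for $w$ with respect to $G'$.
\end{itemize}
Put $L=\exp(\RR\lambda)G'(k)$. A \emph{model curve} is a solution $\ell\colon[T,\infty)\to L$ of $\dot\ell\ell^{-1}=-m(\ell w)$.

\begin{lem}
\label{lem:model}
Assume Theorem~\ref{thm:flow} for sequences of length $r-1$. There is a model curve with any given initial time and initial value in $L$, and every model curve $\ell$ has the following properties.
\begin{itemize}
\item[(i)] $K\ell(t)a(t)^{-1}$ converges, and $t\,m(\ell(t)w)\to\lambda/2$.
\item[(ii)] The vectors $t^{1/2}a(t)w$ and $t^{1/2}\ell(t)w$ are bounded as $t\to\infty$.
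\item[(iii)] If $y$ is a limit point of $t^{1/2}\ell(t)w$, and $\xi\in\fr\cap\fp$ satisfies $\xi y=0$, then $e^\xi\in L$.
\end{itemize}
\end{lem}

\begin{proof}
Let $m'$ be the gradient map for $G'$ on $N$. The weight spaces of $\lambda$ in $N$ are orthogonal, so for $y\in N_1$ the element $m(y)$ commutes with $\lambda$, and
$$
m(y)=m'(y)+\frac{\|y\|^2}{2|\lambda|^2}\lambda .
$$
Write $\ell=e^{-\phi\lambda}\ell'$ with $\phi\in\RR$ and $\ell'\in G'(k)$, and put $y=\ell'w$. The equation for $\ell$ becomes
$$
\dot\ell'\ell'^{-1}=-e^{-2\phi}m'(y),\qquad \frac{d}{dt}e^{2\phi}=\frac{\|y\|^2}{|\lambda|^2}.
$$
Thus $\ell'$ is a flow line for $G'$ and $w$ in the time variable $s=\int_T^te^{-2\phi}$, and $\frac{d}{ds}\|y\|^2=-4|m'(y)|^2$. In particular $\|y\|$ is non-increasing and the solution exists for all $t\geq T$. Since $0\notin\ovl{G'\cdot w}$, the ratio $\|y\|^2/|\lambda|^2$ tends to some $b>0$. Hence $e^{2\phi}\sim bt$ and $s\sim b^{-1}\log t$. It follows that $\phi-\frac12\log t$ converges, and that $\log_is-\log_{i+1}t$ converges for each $i\geq1$.

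Let $a'$ be the curve attached to $(\lambda_2,\ldots,\lambda_r)$, so that $a(t)=e^{-\frac12\lambda\log t}a'(\log t)$. Then
$$
\ell a^{-1}=\big(\ell'a'(s)^{-1}\big)\cdot a'(s)a'(\log t)^{-1}e^{(\frac12\log t-\phi)\lambda}.
$$
The first factor converges modulo $K\cap G'$, by hypothesis and Example~\ref{ex:linear}. The remaining product converges by the previous paragraph. So $K\ell a^{-1}$ converges.

The vector $a'(s)w$ converges: this is trivial if $r=1$, and otherwise follows from (B1) for $\lambda_2$. This proves (ii). It also shows that $y$ converges modulo $K\cap G'$. Therefore $|m'(y)|$ converges, and the limit is $0$ because $\int|m'(y)|^2ds<\infty$. Hence $t\,m(\ell w)=te^{-2\phi}m(y)\to\lambda/2$, which completes the proof of (i).

In (iii) we have $m(y)=\lambda/2$. Put $\kappa=[\xi,m(y)]\in\fk$. Since $\xi$ is symmetric and kills $y$,
$$
-(\kappa,\kappa)=(m(y),[\xi,\kappa])=\tfrac12\langle[\xi,\kappa]y,y\rangle=0 .
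$$
So $\xi$ commutes with $\lambda$. It therefore lies in $\RR\lambda\oplus{\rm Lie}(G')$, and $e^\xi\in L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
For $h\in G(k)$ we may replace $(x,\bl,g)$ by $(hx,h\bl h^{-1},gh^{-1})$. So assume that $\mu(x_0)=0$.

Suppose $r=0$, so that $x=x_0$. Apply Lemma~\ref{lem:contract} with $\gamma=1$. Then $\xi$ is bounded and $\int\|\xi x\|^2dt<\infty$. So along some sequence of times tending to infinity, $\xi$ tends to an element $\xi_\infty$ with $\xi_\infty x=0$. The point $Ke^{\xi_\infty}$ is a constant flow line. Its distance from $Kg(t)$ is non-increasing, and hence tends to $0$. Now let $r\geq1$.

\smallskip
\noindent{\bf Step 1: the slice.} For $\eta\in\fk$ and $\xi\in\fp$, equivariance gives
$$
\langle\xi x_0,\eta x_0\rangle=(d\mu(\eta x_0),\xi)=([\eta,\mu(x_0)],\xi)=0 .
$$
So the identity component $R$ of the stabiliser of $x_0$ is self-adjoint. Conjugating by an element of $R(k)$, we may assume that $\lambda_1\in\fp$. Consider the $R$-submodule $T_{x_0}X$ of $V$, with the inner product given by the metric. For $\xi\in\fr\cap\fp$, the function $(\mu,\xi)$ has a critical point at $x_0$ with Hessian $\langle\xi\,\cdot\,,\cdot\rangle$. Thus $\xi$ is symmetric, and the inner product is compatible for $R$. The orthogonal complement $N$ of $\fg x_0$ in $T_{x_0}X$ is therefore an $R$-module. It embeds in $V/\fg x_0$, and $d\mu_{x_0}$ vanishes on it.

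The component $x_1$ is the leading term of a curve in $X$ tending to $x_0$, so it lies in $T_{x_0}X$. Write $x_1=w+\eta x_0$ with $w\in N_1$ and $\eta\in\fg_1$. Replace $x$ by $e^{-\eta}x$ and $g$ by $ge^\eta$. The sequence $\bl$ remains balanced, and the assertion is unchanged by Lemma~\ref{lem:asymp}(i). So we may assume that $x_1=w$. By Lemma~\ref{lem:embed}, we are now in the situation of Lemma~\ref{lem:model}.

\smallskip
\noindent{\bf Step 2: approximate solutions.} Let $\fq$ be the orthogonal complement of $\fr\cap\fp$ in $\fp$. The form $\langle\xi x_0,\xi'x_0\rangle$ is positive definite on $\fq$. By the implicit function theorem, there is a smooth map $\zeta$ from a neighbourhood of $x_0$ in $X$ to $\fq$ such that
$$
\zeta(x_0)=0,\qquad \mu(e^{\zeta(y)}y)\in\fr\cap\fp .
$$
Its derivative at $x_0$ vanishes on $N$, because that of $\mu$ does.

Choose $0<\delta<\frac12$ with $a(t)x_{>1}=O(t^{-1/2-\delta})$. Let $\ell$ be a model curve with $d(K\ell(t),Ka(t))\leq D$ on its domain. In the estimates of this step, the implied constants and the time from which they hold depend on $D$, but not otherwise on $\ell$. Put $n=\ell w$. As $\ell a^{-1}$ lies in a compact set depending only on $D$, we have
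$$
n=O(t^{-1/2}),\qquad \ell x=x_0+n+O(t^{-1/2-\delta}),\qquad \frac{d}{dt}\ell x=-m(n)(\ell x-x_0)=O(t^{-3/2}).
$$
Therefore $\zeta:=\zeta(\ell x)$ satisfies $\zeta=O(t^{-1/2-\delta})$ and $\dot\zeta=O(t^{-3/2})$. Put $\gamma=e^\zeta\ell$ and $z=\gamma x$. Then
\begin{equation}
\label{eqn:z}
z=x_0+n+O(t^{-1/2-\delta}),\qquad \dot\gamma\gamma^{-1}=-m(n)+O(t^{-3/2}).
\end{equation}
For $\xi\in\fr\cap\fp$, Taylor expansion at $x_0$ gives $(\mu(z),\xi)=\frac12\langle\xi n,n\rangle+O(t^{-1-\delta})$. Since $\mu(z)\in\fr\cap\fp$, we get $\mu(z)=m(n)+O(t^{-1-\delta})$. So $K\gamma$ has defect $O(t^{-1-\delta})$. By Lemma~\ref{lem:contract}, for large $T$ we have
\begin{equation}
\label{eqn:shadow}
\sup_{t\geq T}d(Kg(t),K\ell(t))\leq d(Kg(T),K\ell(T))+O(T^{-\delta}).
\end{equation}

\smallskip
\noindent{\bf Step 3: convergence.} Fix one model curve $\ell$. Step 2 applies to it by Lemma~\ref{lem:model}(i). Write $Kg=Ke^\xi\gamma$. Then $\xi$ is bounded, so the points $e^{s\xi}z$ with $0\leq s\leq1$ lie in a compact subset of $X$. On this set the metric is comparable with a fixed norm on $V$. Integrating \eqref{eqn:diss}, and using $\xi e^{s\xi}z=e^{s\xi}\xi z$, we obtain $\int\|\xi z\|^2dt<\infty$.

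Hence there are times $t_j\to\infty$ at which $t^{1/2}\xi z\to0$. Passing to a subsequence, we may assume that $\xi\to\xi_\infty$ and $t^{1/2}n\to y$ at these times. By \eqref{eqn:z},
$$
t_j^{1/2}\xi(t_j)x_0+\xi_\infty y\to0 .
$$
It follows that $\xi_\infty x_0=0$ and $\xi_\infty y\in\fg x_0$. The first statement says that $\xi_\infty\in\fr$, so $\xi_\infty y$ also lies in $N$. Thus $\xi_\infty y=0$, and $e^{\xi_\infty}\in L$ by Lemma~\ref{lem:model}(iii).

Let $\ell_j$ be the model curve on $[t_j,\infty)$ with $\ell_j(t_j)=e^{\xi_\infty}\ell(t_j)$. Lemma~\ref{lem:contract}, applied to $R$ and $N$, gives $d(K\ell_j,K\ell)\leq|\xi_\infty|$. So one value of $D$ serves for all the $\ell_j$. Moreover,
$$
d(Kg(t_j),K\ell_j(t_j))=d(Ke^{\xi(t_j)}e^{\zeta(t_j)},Ke^{\xi_\infty})\to0 .
$$
By \eqref{eqn:shadow}, $\sup_{t\geq t_j}d(Kga^{-1},K\ell_ja^{-1})\to0$ as $j\to\infty$. Each curve $K\ell_ja^{-1}$ converges, so $Kga^{-1}$ satisfies the Cauchy criterion.
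\end{proof}

In view of Remark~\ref{rem:IN}, the next statement is the conjecture of \cite{IN} with convergence in place of boundedness.

\begin{cor}
\label{cor:conj}
Let $k=\CC$, and let $Y$ be a smooth projective $G$-variety with an ample linearised line bundle carrying a $K$-invariant Hermitian metric of positive curvature. Let $x\in Y$ be semistable, and let $X\ni x$ be the affine open set where some invariant section of a positive power of the bundle does not vanish. Let $\bl$ be equivalent to a balanced sequence for $x\in X$. Then $Kg(t)a_\bl(t)^{-1}$ converges for every negative gradient line $Kg(t)$ of the Kempf--Ness function of $x$.
\end{cor}

\begin{proof}
Here $X$ is embedded as a closed subvariety of a module. The gradient lines are the flow lines for the moment map. The orbit of $x_0$ is closed in $X$, hence polystable, so the moment map vanishes somewhere on it by the Kempf--Ness Theorem \cite{KN}, \cite{kirwan}. Apply Theorem~\ref{thm:flow}, and use Lemma~\ref{lem:asymp}(i) to pass to an equivalent sequence.
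\end{proof}

The same proof applies when $Y$ is only projective over an affine variety, for any metric for which the moment map has a zero on each polystable orbit. We also record an algebraic consequence.

\begin{cor}
\label{cor:unique}
Over any field $k$ of characteristic $0$, two balanced sequences for the same vector are equivalent.
\end{cor}

\begin{proof}
All the data are defined over a finitely generated subfield of $k$, which embeds in $\CC$. By Lemma~\ref{lem:filt}, equivalence can be tested after a field extension, so we may take $k=\CC$. Apply Theorem~\ref{thm:flow} to the two sequences and a single flow line from Example~\ref{ex:linear}, and then use Lemma~\ref{lem:asymp}(ii).
\end{proof}

\section{The harmonic map flow}
\label{sec:heat}

Let $k=\RR$ or $\CC$. Let $M$ be a closed connected Riemannian manifold with universal cover $\widetilde M$ and fundamental group $\Gamma$. All integrals over $M$, including $L^2$ products, are taken with respect to the volume measure scaled to have total mass $1$.

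Given $\rho\colon\Gamma\to G(k)$, a map $u\colon\widetilde M\to\cS$ is \emph{$\rho$-equivariant} if $u(\gamma p)=u(p)\rho(\gamma)^{-1}$. Its energy is $E(u)=\frac12\int_M|du|^2$. The tension field $\tau(u)={\rm tr}\,\nabla du$ is minus the $L^2$ gradient of $E$, and $u$ is \emph{harmonic} if $\tau(u)=0$. We use two known facts; see \cite{ES}, \cite{corlette}, \cite{labourie}. First, the \emph{heat flow} $\partial_tu=\tau(u)$ has a smooth equivariant solution for all $t\geq0$ with any smooth equivariant initial value. Second, an equivariant harmonic map exists if $\rho$ is reductive.

The following comparison principle goes back to Hartman \cite{hartman}. For equivariant maps $u$ and $v$, the function $d(u,v)$ descends to $M$, and we write $d_2(u,v)$ for its $L^2$ norm.

\begin{lem}
\label{lem:max}
Let $u_t$ be a heat flow, and let $v_t$ be a family of $\rho$-equivariant maps, $C^2$ in space and $C^1$ in time, with $|\partial_tv-\tau(v)|\leq\varepsilon(t)$. There is a constant $C$ depending only on $M$ such that
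$$
\sup_Md(u_t,v_t)\leq C\,d_2(u_T,v_T)+\int_T^t\varepsilon\qquad\text{for }t\geq T+1 .
$$
\end{lem}

\begin{proof}
For $\eta>0$, the function $(d^2+\eta^2)^{1/2}$ on $\cS\times\cS$ is smooth, convex, and $1$-Lipschitz in each variable. So its composite $\psi$ with $(u,v)$ satisfies $(\partial_t-\Delta_M)\psi\leq\varepsilon$. The maximum principle gives $\psi_t\leq e^{(t-T)\Delta_M}\psi_T+\int_T^t\varepsilon$. The heat kernel of $M$ is bounded uniformly for times at least $1$. Now let $\eta\to0$.
\end{proof}

\begin{thm}
\label{thm:heat}
Let $\rho\colon\Gamma\to G(k)$ be any homomorphism, let $\bl$ be balanced for $\rho$, and let $\rho_0=c_\bl\circ\rho$ be the resulting semisimplification. For every $\rho$-equivariant heat flow $u_t$, the maps $u_t\,a_\bl(t)^{-1}$ converge, locally uniformly on $\widetilde M$, to a $\rho_0$-equivariant harmonic map.
\end{thm}

\begin{proof}
We follow the proof of Theorem~\ref{thm:flow}, with a space of connections in place of $X$. Note that Lemma~\ref{lem:model} now holds unconditionally.

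\smallskip
\noindent{\bf Step 1: the gradient map.} Let $\sigma$ be a $\rho_0$-equivariant harmonic map. After conjugating, we may assume that $\sigma(p_0)=K$ for some point $p_0$. Let $\fG$ be the flat bundle on $M$ with fibre $\fg$ defined by $\Ad\circ\rho_0$, and write $d$ for its flat connection. The Cartan decompositions at the points $\sigma(p)$ give a splitting $\fG=\fK\oplus\fP$. They also give a fibre metric, equal to $(\ ,\ )$ on $\fP$ and to its negative on $\fK$, for which $\ad\,\fP$ acts by symmetric operators. Put $\Psi=d\sigma\in\Omega^1(\fP)$. Then $d=\nabla-\ad\,\Psi$, where $\nabla$ preserves the splitting.

A gauge transformation is a map $g\colon\widetilde M\to G(k)$ with $g(\gamma p)=\rho_0(\gamma)g(p)\rho_0(\gamma)^{-1}$. It acts on $\Omega^1(\fG)$ by $g\cdot B=\Ad(g)B-dg\,g^{-1}$. The infinitesimal action of $\xi\in\Omega^0(\fG)$ is $-d_B\xi$, where $d_B=d+\ad\,B$. Put $\Phi=\Psi-B_\fP$, and define $\mu(B)\in\Omega^0(\fP)$ by
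$$
\langle\mu(B),\xi\rangle=\langle\Phi,d_B\xi\rangle=\langle\Phi,\nabla\xi+[B_\fK,\xi]\rangle\qquad(\xi\in\Omega^0(\fP)).
$$
Suppose $h\colon\widetilde M\to G(k)$ satisfies
\begin{equation}
\label{eqn:h}
h(\gamma p)=\rho_0(\gamma)h(p)\rho(\gamma)^{-1},
\end{equation}
and put $B=-dh\,h^{-1}$. The map $\sigma h$ is $\rho$-equivariant. Right translation by $h$ identifies vector fields along it with sections of $\fP$, and identifies its derivative with $\Phi$. Differentiating $E(\sigma e^{s\xi}h)$ at $s=0$ gives
\begin{equation}
\label{eqn:tension}
\tau(\sigma h)=-\mu(B).
\end{equation}
This calculation is also valid with $\rho_0$ in place of $\rho$. In particular $\mu(0)=0$.

Since $(d_B\xi)_\fK=-[\Phi,\xi]$, the derivative of $\langle\mu,\xi\rangle$ at $B$ in a direction $C$ is
$$
-\langle C_\fP,d_B\xi\rangle+\langle\Phi,[C_\fK,\xi]\rangle=-\langle C,d_B\xi\rangle .
$$
So $\mu$ has the defining property of a gradient map for the $L^2$ metric. Integrating from $0$ to $B$ gives
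\begin{equation}
\label{eqn:mu}
\langle\mu(B),\xi\rangle=-\langle B,d\xi\rangle+\tfrac12\langle[\xi,B],B\rangle .
\end{equation}

\smallskip
\noindent{\bf Step 2: the slice.} For $\eta\in\Omega^0(\fK)$ we have $\sigma e^{s\eta}=\sigma$, so $\mu(e^{s\eta}\cdot0)=0$. Differentiating, we get $\langle d\eta,d\xi\rangle=0$ for all $\xi\in\Omega^0(\fP)$. Hence the elliptic operator $d^*d$ on $\Omega^0(\fG)$ preserves the splitting. Its kernel is the Lie algebra $\fr$ of $R=C_G(\rho_0(\Gamma))^0$. So $R$ is self-adjoint, and $\fr\cap\fp$ is the space of $d$-parallel sections lying in $\fP$. On this space the $L^2$ product is $(\ ,\ )$.

If $\kappa\in K\cap R$, then the distance between the harmonic maps $\sigma$ and $\sigma\kappa$ is subharmonic on $M$, hence constant, and it vanishes at $p_0$. So $\sigma\kappa=\sigma$, and $\kappa$ acts isometrically on $\fG$. It follows that $R(k)$ commutes with both $d$ and $d^*$. The space $N$ of harmonic $1$-forms with values in $\fG$ is therefore an $R$-module, with a compatible inner product given by $L^2$. It is isomorphic to $H^1(\Gamma,\fg)$. Conjugating $\rho$ and $\bl$ by an element of $R(k)$, we may assume that $\lambda_1\in\fp$.

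Suppose $r\geq1$; we deal with $r=0$ at the end. Write $\rho=\exp(c)\rho_0$ as in Lemma~\ref{lem:cocycle}. The maps $\widetilde M\to\exp\fg_{\geq1}$ satisfying \eqref{eqn:h} are the sections of a bundle on $M$ with contractible fibres, so there is a smooth one, say $f$. Put $A=-df\,f^{-1}=A_1+A_{>1}$. If $f_1$ is the component of $\log f$ of weight $1$, then
$$
A_1=-df_1,\qquad f_1(\gamma p)=\Ad(\rho_0(\gamma))f_1(p)-c_1(\gamma).
$$
So $A_1$ is closed and represents $[c_1]$ up to sign. Replacing $f$ by $e^\eta f$, with $\eta\in\Omega^0(\fG_1)$, changes $A_1$ by $-d\eta$. So we may assume that $w:=A_1$ is harmonic. By Lemmas~\ref{lem:embed} and \ref{lem:cocycle}, we are in the situation of Lemma~\ref{lem:model}.

\smallskip
\noindent{\bf Step 3: approximate solutions.} Let $W$ be the finite-dimensional space of smooth forms spanned by $N$ and $\Ad(R(k))A$. Let $\fq$ be the $L^2$-orthogonal complement of $\fr\cap\fp$ among the sections of $\fP$, with projection $\pi$. Fix $0<\beta<1$. The assignment $(\zeta,B)\mapsto\pi\mu(e^\zeta\cdot B)$ is a smooth map from $(\fq\cap C^{2,\beta})\times W$ to $\fq\cap C^{0,\beta}$. By \eqref{eqn:mu}, its derivative in $\zeta$ at the origin is the isomorphism $d^*d$, and its derivative in $B$ vanishes on $N$. So there is a smooth map $B\mapsto\zeta(B)\in C^{2,\beta}$, defined near $0$ in $W$, such that
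$$
\zeta(0)=0,\qquad \mu(e^{\zeta(B)}\cdot B)\in\fr\cap\fp ,
$$
and its derivative at $0$ vanishes on $N$.

Choose $0<\delta<\frac12$ with $\Ad(a(t))A_{>1}=O(t^{-1/2-\delta})$. Let $\ell$ be a model curve with $d(K\ell,Ka)\leq D$, and put $n=\Ad(\ell)w$. Exactly as before, and with the same uniformity in $\ell$,
$$
n=O(t^{-1/2}),\qquad \ell\cdot A=n+O(t^{-1/2-\delta}),\qquad \frac{d}{dt}\,\ell\cdot A=O(t^{-3/2}).
$$
So $\zeta:=\zeta(\ell\cdot A)$ satisfies $\zeta=O(t^{-1/2-\delta})$ and $\dot\zeta=O(t^{-3/2})$ in $C^{2,\beta}$. The form $z=e^\zeta\ell\cdot A$ equals $n+O(t^{-1/2-\delta})$ uniformly on $M$. Now $\mu(z)$ lies in $\fr\cap\fp$, so \eqref{eqn:mu} with $\xi$ parallel gives $\mu(z)=m(n)+O(t^{-1-\delta})$. By \eqref{eqn:tension}, the $\rho$-equivariant maps $v_t=\sigma e^\zeta\ell f$ satisfy
\begin{equation}
\label{eqn:v}
\tau(v_t)=-m(n)+O(t^{-1-\delta}),\qquad \partial_tv_t=-m(n)+O(t^{-3/2}),
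\end{equation}
uniformly on $M$.

We also have $v_ta^{-1}=\sigma e^\zeta(\ell a^{-1})(afa^{-1})$. Here $\zeta\to0$, the factor $\ell a^{-1}$ converges in $R(k)$ modulo $K\cap R$, and $afa^{-1}\to1$ locally uniformly by Lemma~\ref{lem:asymp}(i). As $K\cap R$ fixes $\sigma$, the maps $v_ta^{-1}$ converge locally uniformly to $\sigma h$ for some $h\in R(k)$.

\smallskip
\noindent{\bf Step 4: convergence.} Fix one model curve $\ell$, and write $u_t=\sigma e^\xi e^\zeta\ell f$ with $\xi(t)$ a section of $\fP$. By \eqref{eqn:v} and Lemma~\ref{lem:max}, $\xi$ is bounded uniformly in space and time. The proof of Lemma~\ref{lem:contract}, integrated over $M$, gives
$$
\frac12\frac{d}{dt}\|\xi\|^2\leq-\int_0^1\|d_{e^{s\xi}\cdot z}\,\xi\|^2ds+O(t^{-1-\delta}).
$$
Since $d_{e^{s\xi}\cdot z}\,\xi=\Ad(e^{s\xi})d_z\xi$, we deduce that $\int\|d\xi+[z,\xi]\|^2dt<\infty$. Choose times $t_j\to\infty$ at which $t^{1/2}\|d\xi+[z,\xi]\|\to0$. Then $\|d\xi(t_j)\|\to0$. By the Poincar\'e inequality we may assume that $\xi(t_j)$ converges in $L^2$ to some $\xi_\infty\in\fr\cap\fp$. We may also assume that $t_j^{1/2}n(t_j)\to y\in N$. Then
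$$
t_j^{1/2}d\xi(t_j)+[y,\xi_\infty]\to0\quad\text{in }L^2 .
$$
The first term is exact and the second is harmonic, so they are orthogonal. Hence $[y,\xi_\infty]=0$, and $e^{\xi_\infty}\in L$ by Lemma~\ref{lem:model}(iii).

Let $\ell_j$ be the model curve with $\ell_j(t_j)=e^{\xi_\infty}\ell(t_j)$, and let $v^j_t$ be the corresponding maps from Step 3. As before, one value of $D$ serves for all $j$, and $d_2(u_{t_j},v^j_{t_j})\to0$. By Lemma~\ref{lem:max},
\begin{equation}
\label{eqn:close}
\epsilon_j:=\sup_{t\geq t_j+1}\ \sup_Md(u_t,v^j_t)\to0 .
\end{equation}
Each family $v^j_ta^{-1}$ converges locally uniformly to some $\sigma h_j$ with $h_j\in R(k)$. So $u_ta^{-1}$ converges locally uniformly, to a map within $\epsilon_j$ of $\sigma h_j$ for every $j$. Evaluating at $p_0$ shows that the $h_j$ lie in a compact set. The limit is therefore $\sigma h$ for some $h\in R(k)$, and this map is harmonic and $\rho_0$-equivariant.

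Finally, suppose $r=0$, so that $\rho=\rho_0$. Step 4 applies with $f=\ell=1$ and $\zeta=z=n=0$, and with the constant families $v^j_t=\sigma e^{\xi_\infty}$.
\end{proof}

\begin{cor}
\label{cor:energy}
In Theorem~\ref{thm:heat}, let $E_\infty=\lim_{t\to\infty}E(u_t)$. Then
$$
\lim_{t\to\infty}t\,\big(E(u_t)-E_\infty\big)=\tfrac14|\lambda_1|^2 .
$$
\end{cor}

\begin{proof}
The energy is convex along geodesic homotopies. Hence
$$
|E(u)-E(v)|\leq\max(\|\tau(u)\|,\|\tau(v)\|)\,d_2(u,v),\qquad
\frac12\frac{d}{ds}d_2(u_s,v)^2\leq E(v)-E(u_s),
$$
and $\|\tau(u_s)\|$ is non-increasing. Let $v_t$ be as in Step 3. Its tension and its speed are $O(1/t)$, so $d_2(u_t,v_t)$ and $d_2(u_{t/2},v_t)$ are bounded. Convexity at $v_t$ gives $E(u_t)\geq E(v_t)-O(1/t)$. Thus for $t/2\leq s\leq t$,
$$
E(v_t)-E(u_s)\leq O(1/t)-(t-s)\|\tau(u_t)\|^2 .
$$
Integrating the differential inequality over $[t/2,t]$, with $v=v_t$, gives $\|\tau(u_t)\|=O(1/t)$.

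By \eqref{eqn:close}, it follows that $|E(u_t)-E(v^j_t)|\leq C\epsilon_j/t$ for large $t$, with $C$ independent of $j$. By \eqref{eqn:v} and Lemma~\ref{lem:model}(i),
$$
t^2\frac{d}{dt}E(v^j_t)=-t^2\langle\tau(v^j_t),\partial_tv^j_t\rangle\to-\tfrac14|\lambda_1|^2 .
$$
So $t(E(v^j_t)-E_\infty)\to\frac14|\lambda_1|^2$. Now let $j\to\infty$.
\end{proof}

\section{Canonical semisimplification}
\label{sec:ss}

We return to an arbitrary field $k$ of characteristic $0$. By \cite[Cor.\ 3.5]{BMR}, a subgroup $H$ of $G(k)$ is $G$-completely reducible over $k$ if and only if its Zariski closure is reductive. As in \cite[Def.\ 4.1]{BMR}, we call $c_\bl(H)$ a \emph{$k$-semisimplification} of $H$ if $H\subseteq P_\bl$ and $c_\bl(H)$ is $G$-completely reducible over $k$.

\begin{defn}
The \emph{canonical class} $\Lambda_G(H)$ is the equivalence class of sequences containing the balanced sequences for $H$. It exists by Proposition~\ref{prop:exist} and Corollary~\ref{cor:unique}.
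\end{defn}

\begin{thm}
\label{thm:functor}
Let $H$ be a subgroup of $G(k)$ and let $\bl\in\Lambda_G(H)$.
\begin{enumerate}
\item[(a)] The group $c_\bl(H)$ is a $k$-semisimplification of $H$. The sequence $\bl$ is zero if and only if $H$ is $G$-completely reducible over $k$.
\item[(b)] If $f\colon G\to\widetilde G$ is any homomorphism of reductive $k$-groups, then $f\circ\bl\in\Lambda_{\widetilde G}(f(H))$. No compatibility between the forms on the two Lie algebras is required.
\item[(c)] The class $\Lambda_G(H)$ does not depend on the form, and $N_{G(k)}(H)\subseteq P_\bl$.
\item[(d)] The sequence $\bl$ stays in the canonical class if we extend the field or replace $H$ by a subgroup of finite index.
\end{enumerate}
\end{thm}

\begin{proof}
Equivalent sequences have equivalent images under $f$, and they give $G(k)$-conjugate groups $c_\bl(H)$. So we may assume that $\bl$ is balanced for a generic tuple ${\mathbf h}$.

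(a) The entries of ${\mathbf h}$ preserve the filtration $F_\bl k^n$, and hence so does $H$. The tuple $c_\bl({\mathbf h})={\mathbf h}_0$ has a closed orbit, and it generates the same algebra as $c_\bl(H)$. So $c_\bl(H)$ acts semisimply on $k^n$. Moreover, $H$ is $G$-completely reducible over $k$ if and only if the empty sequence is balanced for ${\mathbf h}$. The second assertion now follows from Corollary~\ref{cor:unique}.

(b) Enlarge ${\mathbf h}\in H^m$ so that $f({\mathbf h})$ is generic for $f(H)$, and let $\bn$ be balanced for $f({\mathbf h})$. As in the proof of Corollary~\ref{cor:unique}, we may assume that $k=\CC$. Let $M$ be a closed orientable surface of genus $m$. Its fundamental group $\Gamma$ maps onto the free group of rank $m$, so ${\mathbf h}$ defines a homomorphism $\rho\colon\Gamma\to G(\CC)$. Then $\bl$ is balanced for $\rho$, and $\bn$ is balanced for $f\circ\rho$.

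Choose a maximal compact subgroup $\widetilde K$ of $\widetilde G(\CC)$ containing $f(K)$. The induced map $\bar f$ of symmetric spaces is equivariant and takes parametrised geodesics to parametrised geodesics. So if $u_t$ is a heat flow for $\rho$, then $\bar f\circ u_t$ is a heat flow for $f\circ\rho$. Fix $p\in\widetilde M$ and apply Theorem~\ref{thm:heat} to both flows. The curve $\bar f(u_t(p))$ stays at bounded distance from $\widetilde Ka_{f\circ\bl}(t)$ and from $\widetilde Ka_\bn(t)$. By Lemma~\ref{lem:asymp}(ii), $f\circ\bl$ and $\bn$ are equivalent.

(c) Apply (b) to the identity map, with two different forms, and to conjugation by $g\in N_{G(k)}(H)$. In the second case $g\bl g^{-1}=u\bl u^{-1}$ for some $u\in R_u(P_\bl)(k)$, so $g\in P_\bl$.

(d) The statement about fields is clear from the definitions. Let $H_1$ have finite index in $H$. Enlarge ${\mathbf h}$ so that its entries include a generic tuple for $H_1$. With $\rho$ as in (b), the subgroup $\rho^{-1}(H_1)$ has finite index in $\Gamma$, and we may again pass to $k=\CC$. A heat flow for $\rho$ is also a heat flow for the corresponding finite cover of $M$, and we conclude as in (b).
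\end{proof}

Now let $V$ be a finite-dimensional representation over $k$ of an arbitrary group. Write $F^\bullet V$ for the filtration defined by the canonical class of the image of the group in $\GL(V)$.

\begin{cor}
\label{cor:tensor}
The filtration $F^\bullet V$ consists of subrepresentations and has semisimple quotients. It is concentrated in weight $0$ if and only if $V$ is semisimple. For any two representations $V$ and $W$ and any $b\in\QQ^\infty$,
$$
F^b(V\oplus W)=F^bV\oplus F^bW,\qquad F^b(V\otimes W)=\sum_{c+c'=b}F^cV\otimes F^{c'}W .
$$
Likewise, the filtrations on the dual and on the symmetric and exterior powers of $V$ are those induced by $F^\bullet V$.
\end{cor}

\begin{proof}
The first two assertions are Theorem~\ref{thm:functor}(a). For the rest, take $G=\GL(V)\times\GL(W)$, and apply Theorem~\ref{thm:functor}(b) to the two projections and to the representation of $G$ in question.
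\end{proof}

\begin{ex}
Let $H$ be generated by $\exp e$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple in $\fg$, and put $\lambda=h/2$. In Lemma~\ref{lem:cocycle}, $\rho_0$ is trivial and $[c_1]=e\in H^1({\mathbb Z},\fg)=\fg$. Over $\CC$ we can choose $K$ so that $f$ is the adjoint of $e$. Then $m(e)$ is a multiple of $h$, so $G'\cdot e$ is closed by the Kempf--Ness Theorem. Thus $(\lambda)$ is balanced, and for $G=\GL(V)$ we recover the monodromy filtration, up to indexing.
\end{ex}

\begin{ex}
Later terms do occur. We adapt the zigzag quiver of \cite{HKKP}. Let $H\subseteq\GL_4(k)$ be generated by a diagonal matrix with distinct entries together with $1+E_{13}$, $1+E_{23}$ and $1+E_{24}$, and use the trace form. Put
$$
\lambda_1=\tfrac12{\rm diag}(1,1,-1,-1),\qquad\lambda_2=\tfrac12{\rm diag}(-1,1,-1,1).
$$
Here $R$ is the diagonal torus, and $[c_1]$ has three non-zero components, with the weights of $E_{13}$, $E_{23}$ and $E_{24}$. The first and third weights are opposite on $G'$, so the sum of those two components has a closed $G'$-orbit. The cocharacter $\lambda_2$ fixes this sum and has weight $1$ on $E_{23}$, and the group in the next derived triple consists of scalars. So $(\lambda_1,\lambda_2)$ is balanced. Over $\RR$ or $\CC$, every heat flow with monodromy group $H$ therefore has a non-zero $\log\log t$ term.
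\end{ex}

\begin{rem}
The hypothesis on the characteristic cannot be dropped from Theorem~\ref{thm:functor}. Parts (a) and (b) together imply that homomorphisms preserve complete reducibility. In characteristic $p$ this fails already for $\SL_2$ acting on the $p$th symmetric power of its natural module.
\end{rem}

\end{document}
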